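\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\Per}{\operatorname{Per}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{On the distance between noiseless boson sampling and a classical sampler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We determine how closely a simple classical algorithm imitates a noiseless
boson sampler with $n$ photons and a Haar random interferometer on $m$ modes.
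The algorithm takes $O(mn)$ operations. Uniformly in $m\ge n$, and with
overwhelming probability, the total variation distance between the two output
distributions tends to $1/e$, and their likelihood ratio is asymptotically
exponential. Thus boson sampling is not classically hard at any fixed accuracy
above $1/e$, and every property shared by almost all quantum outputs is shared
by almost all classical ones. The constant $1/e$ is optimal among samplers which
depend only on the column space of the transmission matrix.
\end{abstract}

\section{Introduction}

Let $A$ be an $m\times n$ complex matrix with orthonormal columns. Denote by
$\cN$ the set of vectors $\nu=(\nu_1,\ldots,\nu_m)$ of non-negative integers
with sum $n$, and by $A_\nu$ the $n\times n$ matrix containing $\nu_i$ copies of
the $i$-th row of $A$. The boson sampling distribution on $\cN$ is
\begin{equation}\label{defP}
\cP_A(\nu)=\frac{|\Per A_\nu|^2}{\nu!},\qquad \nu!=\nu_1!\cdots\nu_m!\,,
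\end{equation}
where $\Per$ is the permanent. It describes the photon counts when $n$ identical
single photons pass through a lossless interferometer. Throughout the paper $A$
consists of the first $n$ columns of a Haar distributed matrix from $U(m)$.

Aaronson and Arkhipov \cite{AA1} showed, under two conjectures on Gaussian
permanents and for $m$ a sufficiently large power of $n$, that a classical
algorithm sampling from $\cP_A$ to arbitrary inverse polynomial accuracy in
polynomial time would collapse the polynomial hierarchy. Accuracy is measured
here by the total variation distance
\[
d(\cP,\cQ)=\sum_\nu\big(\cP(\nu)-\cQ(\nu)\big)_+\in[0,1].
\]
Their theorem leaves open what happens at a fixed, possibly large, distance. For
output probabilities obeying the Porter--Thomas (exponential) law, the uniform
distribution is at distance $1/e$. Boson sampling is different. In reply to
\cite{GKAE}, Aaronson and Arkhipov \cite{AA2} proved that a polynomial time test
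based on row norms separates $\cP_A$ from the uniform distribution. They also
raised the question of how well a better classical ``mockup'' can imitate
$\cP_A$.

Several mockups have been considered. Distinguishable particles, fermions and a
row norm sampler appear in \cite{AA2}. Tichy, Mayer, Buchleitner and M\o lmer
\cite{TMBM} proposed a mean-field sampler which reproduces coarse signatures of
bosonic interference, and Oh, Jiang and Fefferman \cite{OJF} gave a heuristic
method for spoofing cross-entropy scores. The rigorous efficient simulations of
generic interferometers known to us rely on noise. In particular, the recent
polynomial time algorithms of Go and Jeong \cite{GJ} and of Lim \cite{Lim} treat a
constant rate of photon loss, and that of Angrisani and Mhiri \cite{AM} treats
thermal loss. For the noiseless distribution (\ref{defP}) we know of no efficient
classical sampler whose distance has been proved to stay away from $1$.

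The purpose of this paper is to provide such a sampler for all $m\ge n$, and to
find its limiting distance exactly. It is the following variant of the
mean-field sampler:
\begin{quote}
Choose a unit vector $u\in\mathbb{C}^n$ uniformly at random. Then place $n$
particles independently, each in mode $i$ with probability $|(Au)_i|^2$.
\end{quote}
This takes $O(mn)$ arithmetic operations, and the resulting counts have the law
\begin{equation}\label{defQ}
\cQ_A(\nu)=\frac{n!}{\nu!}\,\E_u\prod_{i=1}^m|(Au)_i|^{2\nu_i}.
\end{equation}
Below, $C$ and $c$ stand for positive absolute constants which may change from
line to line, and
\[
\delta=n^{-1/6}\log n .
\]

\begin{thm}\label{main}
Let $m\ge n\ge2$. With probability at least $1-\exp(-c\,m\,n^{-1/3})$ over the
choice of $A$,
\begin{equation}\label{hockey}
\sup_{\tau\ge0}\Big|\sum_{\nu\in\cN}\big(\cP_A(\nu)-\tau\cQ_A(\nu)\big)_+
-e^{-\tau}\Big|\le C\delta .
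\end{equation}
In particular $|d(\cP_A,\cQ_A)-1/e|\le C\delta$.
\end{thm}

The sum in (\ref{hockey}) is the integrated tail of the ratio $\cP_A/\cQ_A$ under
$\cQ_A$. Hence this ratio converges in distribution to an exponential variable of
mean one. In other words, the Porter--Thomas law does hold for boson sampling,
once the uniform distribution is replaced by the classical distribution $\cQ_A$.
No restriction is placed on collisions of photons, so the theorem covers both the
dilute regime of \cite{AA1} and the regime $m=O(n)$.

\begin{cor}\label{tests}
On the event (\ref{hockey}), every set $B\subset\cN$ with $\cQ_A(B)=b$ satisfies
\begin{equation}\label{contig}
\frac{b^2}{2}-C\delta\ \le\ \cP_A(B)\ \le\ b\Big(1+\log\frac1b\Big)+C\delta .
\end{equation}
\end{cor}

{\bf Note.} The set $B$ may depend on $A$ in any way, and membership in it need
not be efficiently decidable. Applying (\ref{contig}) to the complement, we see
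that a test which accepts one genuine sample with probability $1-\eta$ accepts
one classical sample with probability at least $1-\sqrt{2\eta+2C\delta}$.\\

The uniform distribution, the fermionic and row norm mockups, and $\cQ_A$ itself
all depend on $A$ only through the projection $AA^*$. Our second result shows
that $\cQ_A$ is asymptotically the best member of this class, whatever the
running time.

\begin{thm}\label{optimal}
Let $m\ge n\ge 2$, and let $\cR_A$ be a probability distribution on $\cN$ which is
a measurable function of $AA^*$. Then
\begin{equation}\label{opt}
\Big|\,\E\,d(\cP_A,\cR_A)-\E\sum_{\nu}\cQ_A(\nu)\,
e^{-\cR_A(\nu)/\cQ_A(\nu)}\Big|\le C\delta .
\end{equation}
Consequently $\E\,d(\cP_A,\cR_A)\ge 1/e-C\delta$.
\end{thm}

Let us describe the method and its antecedents. The distribution $\cQ_A$ is the
average of $\cP_{AV}$ over $V\in U(n)$, so we need the law of a permanent under a
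random rotation of its columns. Unitary averages of permanents were reduced to
Schur functions and complete symmetric functions by Fyodorov \cite{Fy}, and
Nezami \cite{Nez} expressed their higher moments in representation theoretic
terms. Second moments of boson sampling probabilities for general $m$ were
studied by related methods in \cite{Mh}. We need only two copies of the photon
space, whose irreducible components carry a ``spin'' $l=0,\ldots,n$
(Section~\ref{sec2}).

In Section~\ref{sec3} we show that the rotated probability is nearly exponential
if the spin is much smaller than $n^{3/4}$. This uses Stein's method for
eigenfunctions of the Laplacian, in the spirit of Meckes \cite{Me} and Fulman and
Ross \cite{FR}. For $m\le n^{4/3}$ large spins are excluded by an exact average
(Section~\ref{sec4}). For larger $m$ we discard rare matrices and condition on
singular values (Section~\ref{sec5}). Such conditioning parallels the comparison
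of the Sherrington--Kirkpatrick model with its spherical version by Comets
\cite{Co} and by Du and Huang \cite{DH}. The estimate which makes it work here is
elementary: the complete symmetric functions $h_j$ of a positive matrix are
log-concave in $j$, whereas their mean values become log-convex shortly after
$j=n$.

Finally, we should say what is not proved. Theorem~\ref{main} is consistent with
the conjectured hardness at small distance. It does not prevent a
computationally unbounded test from separating the two samplers by using many
samples. We also do not know whether an efficient algorithm outside the class of
Theorem~\ref{optimal} can go below $1/e$. Our constants are not optimized, and
the results are asymptotic.

\section{Permanents and two copies of the photon space}\label{sec2}

Write $(x)_j=x(x+1)\cdots(x+j-1)$. Let $\cH_d$ be the space of homogeneous
polynomials of degree $n$ in $z_1,\ldots,z_d$, with orthonormal basis
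$e_\nu=z^\nu/\sqrt{\nu!}$ and inner product linear in the second argument. Its
dimension is $D_d=(d)_n/n!$, and $|\cN|=D_m$. A $d'\times d$ matrix $Y$ defines a
map $\widehat Y:\cH_d\to\cH_{d'}$ by the substitution
$z_j\mapsto\sum_iY_{ij}z_i$. This correspondence respects products and adjoints.
We put
\[
e=z_1\cdots z_n\in\cH_n,\qquad F_\nu=\widehat A^{\,*}e_\nu\in\cH_n .
\]

\begin{lem}\label{rep}
For $V\in U(n)$,
\begin{equation}\label{PQ}
\cP_{AV}(\nu)=|\langle F_\nu,\widehat Ve\rangle|^2,\qquad
\cQ_{AV}(\nu)=\cQ_A(\nu)=\frac{\|F_\nu\|^2}{D_n}.
\end{equation}
In particular $\cQ_A=\E_V\cP_{AV}$ for Haar distributed $V$, and
$\E\,\cQ_A(\nu)=1/D_m$.
\end{lem}

\begin{proof}
The coefficient of $z^\nu$ in $\widehat Ae=\prod_j\sum_iA_{ij}z_i$ is
$\Per A_\nu/\nu!$, which gives the first formula. For a unit vector $u$ let
$k_u=(\sum_ju_jz_j)^n/\sqrt{n!}$. Then $\widehat Ak_u=k_{Au}$, and (\ref{defQ})
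equals $\E_u|\langle F_\nu,k_u\rangle|^2$. The remaining statements follow from
Schur's lemma, as $\cH_d$ is an irreducible $U(d)$-module.
\end{proof}

We now recall some standard representation theory \cite{Ho,Ma}. Identify
$\cH_d\otimes\cH_d$ with the polynomials of bidegree $(n,n)$ in two sets of
variables $z,z'$. It decomposes without multiplicity into the irreducible
$U(d)$-modules with highest weights
\[
\lambda(l)=(n+l,n-l),\qquad l=0,\ldots,n .
\]
Let $\Pi_l$ be the corresponding orthogonal projections. The symmetric tensors
are the components with $l\equiv n\pmod 2$. The character of the $l$-th component
is the Schur function $s_{\lambda(l)}$, and its dimension is
\begin{equation}\label{dim}
N_l(d)=\frac{(2l+1)\,(d)_{n+l}\,(d-1)_{n-l}}{(n+l+1)!\,(n-l)!}.
\end{equation}
For $d\ge2$, $\xi,\eta\in\cH_d\otimes\cH_d$ and Haar distributed $V\in U(d)$,
Schur orthogonality gives
\begin{equation}\label{schur1}
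\E_V\big|\langle\eta,(\widehat V\otimes\widehat V)\xi\rangle\big|^2
=\sum_l\frac{\|\Pi_l\eta\|^2\,\|\Pi_l\xi\|^2}{N_l(d)} .
\end{equation}
Similarly, if $W$ is a random $d\times d$ Hermitian matrix whose law is invariant
under unitary conjugation, then
\begin{equation}\label{schur2}
\E\big[\langle\xi,\Pi_l(\widehat W\otimes\widehat W)\xi\rangle\,\big|\,
\operatorname{spec}W\big]=\|\Pi_l\xi\|^2\,\frac{s_{\lambda(l)}(W)}{N_l(d)} .
\end{equation}

The group $SU(2)$ acts by mixing $z$ with $z'$. By Howe duality the range of
$\Pi_l$ consists of vectors of spin $l$ and weight zero for this action. We use
two consequences. First, let $R_\theta$ rotate every pair $(z_i,z_i')$ through
the angle $\theta$, and put $x=\cos2\theta$. Then
\begin{equation}\label{char}
\langle\xi,R_\theta\xi\rangle=\sum_l\|\Pi_l\xi\|^2P_l(x),
\end{equation}
where $P_l$ are the Legendre polynomials. If $\xi$ is a normalized monomial, the
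left-hand side is a product over $i$, in which $z_i^a(z_i')^b$ contributes
\begin{equation}\label{site}
c_{ab}=\sum_j(-1)^j\binom aj\binom bj\cos^{a+b-2j}\theta\,\sin^{2j}\theta,
\qquad c_{aa}=P_a(x).
\end{equation}
Second, put $E_{ij}=z_i\,\partial/\partial z_j$. The raising and lowering
operators $J_+=\sum_i z_i\,\partial/\partial z_i'$ and
$J_-=\sum_i z_i'\,\partial/\partial z_i$ satisfy
$J_+J_-=\sum_{i,j}E_{ij}\otimes E_{ji}+n$ in bidegree $(n,n)$. Hence
\begin{equation}\label{casimir}
\sum_{i,j}E_{ij}\otimes E_{ji}=\sum_l\big(l(l+1)-n\big)\Pi_l .
\end{equation}

For $i\ne j$ let $e_{ij}=E_{ij}e/\sqrt2$, which is a normalized monomial in
$\cH_n$. Define
\[
w_l=\|\Pi_l(e\otimes e)\|^2,\qquad a_l=\frac{D_n^2\,w_l}{N_l(n)},
\]
and let $\widetilde w_l$ be the average of $\|\Pi_l(e_{ij}\otimes e_{i'j'})\|^2$
over all $i\ne j$ and $i'\neq j'$.

\begin{lem}\label{weights}
Let $n$ be sufficiently large and $l\equiv n\pmod 2$. Then
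\begin{align}
w_l&=\frac{(2l+1)\,n!}{(n-l)!!\,(n+l+1)!!},\label{wl}\\
\frac{\widetilde w_l}{w_l}&=\frac12+O\Big(\frac1n+\frac{l^2}{n^2}\Big),
\label{wtilde}\\
a_l&\le2\exp\Big(\frac Cn+\frac{Cl^4}{n^3}\Big)\qquad\text{for } l\le n/2 .
\label{al}
\end{align}
\end{lem}

\begin{proof}
By (\ref{char}) and (\ref{site}) we have $\sum_lw_lP_l(x)=x^n$. Thus (\ref{wl}),
which holds for every $n$, is the classical Legendre expansion of a power.

In $e_{ij}\otimes e_{i'j'}$ all but at most four indices carry the exponents
$(1,1)$. So the function (\ref{char}) has the form $x^{n-4}b(x)$, where
$b(x)=b_0+\cdots+b_4x^4$ belongs to a fixed finite list of polynomials. Taking
$\theta=0$ gives $b(1)=1$. Taking $\theta=\pi/2$ gives $b(-1)=0$ unless
$(i,j)=(i',j')$. Hence the average of $b_0+b_2+b_4$ is $1/2+O(n^{-2})$.

Only $b_0,b_2,b_4$ contribute to the coefficient of $P_l$. By (\ref{wl}), the
coefficients of $P_l$ in $x^{N-2}$ and in $x^N$ have the ratio
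\[
\frac{(N-l)(N+l+1)}{N(N-1)}=1+O\Big(\frac1N+\frac{l^2}{N^2}\Big),
\qquad l\le N,\quad l\equiv N \pmod 2 .
\]
Using this for $N=n$ and $N=n-2$ proves (\ref{wtilde}). (For $l=n$ both lower
coefficients vanish, and the estimate is trivial.)

From (\ref{dim}) and (\ref{wl}) we find $a_0=(2n-1)/(n-1)$ for even $n$,
$a_1=(2n-1)(n+1)/n^2$ for odd $n$, and
\[
\frac{a_{l+2}}{a_l}=\frac{n+l+2}{n-l-1}\cdot
\frac{(2n-l-2)(2n-l-3)}{(2n+l)(2n+l+1)} .
\]
With $y=2l+3$, the logarithm of this ratio is
\[
2\artanh\frac{y}{2n+1}-2\artanh\frac{y}{4n-1}-2\artanh\frac{y}{4n-3}.
\]
The terms linear in $y$ have a negative sum. So for $l\le n/2$ the logarithm is
at most $Cy^3/n^3$, and summation gives (\ref{al}).
\end{proof}

\section{Distribution of one probability under rotations of the input}
\label{sec3}

From now on we fix
\begin{equation}\label{L}
L=48\,n^{2/3}\sqrt{\log n},\qquad\text{so that}\qquad L^4/n^3\le C\delta^2 .
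\end{equation}
We assume that $n$ is large enough for Lemma~\ref{weights} to apply and for
$L\le n/2$ to hold. For bounded $n$ the theorems are trivial after enlarging $C$.
For $F\in\cH_n$ define
\[
M_l(F)=\|\Pi_l(F\otimes F)\|^2,\qquad
T(F)=\frac1{D_n^2}\sum_{l>L}a_lM_l(F).
\]
Note that $\sum_lM_l(F)=\|F\|^4$, and that $M_l(F)=0$ unless $l\equiv n\pmod2$.

\begin{prop}\label{stein}
Let $0\ne F\in\cH_n$ and $q=\|F\|^2/D_n$. For Haar distributed $V\in U(n)$ and
every $r\ge0$,
\begin{equation}\label{PT}
\Big|\E_V\big(|\langle F,\widehat Ve\rangle|^2-r\big)_+-q\,e^{-r/q}\Big|
\le\min\Big\{q,\ C\delta q+C\sqrt{T(F)}\Big\}.
\end{equation}
\end{prop}

\begin{proof}
Both terms on the left lie in $[0,q]$, which gives the first bound. For the
second we may assume $\|F\|=1$, by homogeneity. Put
\[
f(V)=\sqrt{D_n}\,\langle F,\widehat Ve\rangle,\qquad X=|f|^2,\qquad
\Delta^2=\delta^2+\sum_{l>L}a_lM_l(F).
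\]
Let $Z$ be exponential with mean one. It suffices to show that
$|\E h(X)-\E h(Z)|\le C\Delta$ for every smooth $h$ with $|h'|\le1$, since
$h(x)=(x-r/q)_+$ is a uniform limit of such functions.

The function $\psi(x)=\E h(Z)-\E h(x+Z)$ satisfies
\[
\psi'-\psi=h-\E h(Z),\qquad\psi(0)=0,\qquad|\psi'|\le1 .
\]
Write $\psi(x)=x\phi(x)$. Then $\phi$ is smooth, $|\phi|\le 1$, and
$|x\phi'|=|\psi'-\phi|\le2$.

Let $\cD_{ij}$ be the complexified left-invariant vector field on $U(n)$ which
corresponds to the $(i,j)$ matrix unit. For $i\ne j$ put
\[
f_{ij}=\cD_{ij}f=\sqrt{2D_n}\,\langle F,\widehat Ve_{ij}\rangle .
\]
We have $\cD_{ij}\bar f=-\overline{f_{ji}}$. Also $\cD_{ij}f_{ji}=2f$, because
$E_{ij}E_{ji}e=2e$. Therefore
\[
\cD_{ij}\big[f_{ji}\,\bar f\,\phi(X)\big]
=2\psi(X)-|f_{ji}|^2\psi'(X)+f_{ij}f_{ji}\,\bar f^{\,2}\phi'(X).
\]
The left-hand side has mean zero, by invariance of Haar measure. Sum over
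$i\ne j$ and introduce
\[
G=\frac{1}{2n(n-1)}\sum_{i\ne j}|f_{ij}|^2,\qquad
H=\frac{1}{2n(n-1)}\sum_{i\ne j}f_{ij}f_{ji}.
\]
We obtain $\E\psi(X)=\E[G\psi'(X)]-\E[H\bar f^{\,2}\phi'(X)]$, whence
\begin{equation}\label{steinbound}
|\E h(X)-\E h(Z)|\le\E|G-1|+2\,\E|H| .
\end{equation}

Schur's lemma gives $\E G=1$, and (\ref{schur1}) gives
\[
\E G^2=\sum_{l\equiv n\ (\mathrm{mod}\ 2)}M_l(F)\,a_l\,
\frac{\widetilde w_l}{w_l}.
\]
By Lemma~\ref{weights} and (\ref{L}), the factor $a_l\widetilde w_l/w_l$ is at
most $1+C\delta^2$ for $l\le L$, and at most $Ca_l$ for all $l$. Hence
$\E(G-1)^2\le C\Delta^2$.

The terms with $i=j$ in (\ref{casimir}) multiply $e\otimes e$ by $n$ in total. So
\[
\sum_{i\ne j}E_{ij}e\otimes E_{ji}e=\sum_l\big(l(l+1)-2n\big)\,\Pi_l(e\otimes e),
\]
and another use of (\ref{schur1}) yields
\[
\E|H|^2=\sum_lM_l(F)\,a_l\Big(\frac{l(l+1)-2n}{2n(n-1)}\Big)^2 .
\]
The last factor is bounded, and it is at most $C\delta^2$ for $l\le L$, where also
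$a_l\le C$. Thus $\E|H|^2\le C\Delta^2$, and (\ref{steinbound}) completes the
proof.
\end{proof}

\section{Mean spin weights for a Haar random interferometer}\label{sec4}

To apply Proposition~\ref{stein} to the vectors $F_\nu$ we must control
$T(F_\nu)$. The natural averaged quantity is
\begin{equation}\label{Omega}
\Omega_l=\frac{D_m}{D_n^2}\,a_l\sum_{\nu\in\cN}\E\,M_l(F_\nu).
\end{equation}

\begin{lem}\label{annealed}
For all $m\ge n$ and $0\le l\le n$,
\begin{equation}\label{Omegabound}
\Omega_l\le(2l+1)\exp\Big(-\frac{l^2}{6m}\Big).
\end{equation}
Moreover $D_m\sum_\nu\E\,\cQ_A(\nu)^2\le(n+1)^2$.
\end{lem}

\begin{proof}
We may suppose that $n-l=2j$ is even, since otherwise $\Omega_l=0$. Apply
(\ref{schur2}) to $W=AA^*$, for which $s_{\lambda(l)}(W)=N_l(n)$. This gives
\[
\Omega_l=\frac{D_m\,w_l\,S_l}{N_l(m)},\qquad
S_l=\sum_\nu\|\Pi_l(e_\nu\otimes e_\nu)\|^2 .
\]
By (\ref{char}) and (\ref{site}), $\sum_lS_lP_l(x)=\sum_\nu\prod_iP_{\nu_i}(x)$.
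This is the coefficient of $t^n$ in $(1-2xt+t^2)^{-m/2}$, that is, the Gegenbauer
polynomial $C_n^{(m/2)}(x)$. Its Legendre coefficients are known
\cite[18.18.16]{DLMF}:
\[
S_l=\frac{(2l+1)\,(\frac m2)_{n-j}\,(\frac{m-1}2)_j}{(\frac32)_{n-j}\;j!}
=\frac{w_l}{n!}\,2^n\Big(\frac m2\Big)_{n-j}\Big(\frac{m-1}2\Big)_j .
\]
Insert this together with (\ref{dim}) and (\ref{wl}). After cancellation,
\begin{equation}\label{Omegaexact}
\Omega_l=(2l+1)\,\frac{(n+l)!!}{(n+l+1)!!}\,\frac{(n-l-1)!!}{(n-l)!!}\;
\frac{\prod_{i\ \mathrm{even},\ n-l\le i<n}\,(m+i)}
{\prod_{i\ \mathrm{odd},\ n\le i<n+l}\,(m+i)} ,
\end{equation}
with $(-1)!!=0!!=1$. The two ratios of double factorials are at most one. Each
product has $\lceil l/2\rceil$ factors, all at most $3m$. When these are paired in
increasing order, each denominator exceeds its numerator by at least $l$. The
last quotient is therefore at most $(1-l/(3m))^{l/2}$, which proves
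(\ref{Omegabound}).

Finally, $\cQ_A(\nu)^2\le\E_V\cP_{AV}(\nu)^2=D_n^{-2}\sum_la_lM_l(F_\nu)$, by
Lemma~\ref{rep} and (\ref{schur1}). Hence
$D_m\sum_\nu\E\,\cQ_A(\nu)^2\le\sum_l\Omega_l\le(n+1)^2$.
\end{proof}

\section{Removing large spins by log-concavity}\label{sec5}

When $m$ is large, (\ref{Omegabound}) gives no decay. We show that the weight of
large spins then comes from matrices which the sampler almost never selects.

\begin{prop}\label{trunc}
For all sufficiently large $n$ and all $m\ge n$ there are events $\cG_\nu$,
$\nu\in\cN$, such that
\begin{equation}\label{two}
\sum_\nu\E\big[\cQ_A(\nu);\,\cG_\nu^c\big]\le\frac Cn,\qquad
\sum_\nu\E\big[\sqrt{T(F_\nu)};\,\cG_\nu\big]\le\frac Cn .
\end{equation}
\end{prop}

\begin{proof}
By the Cauchy--Schwarz inequality, the square of the second sum is at most
\begin{equation}\label{CS}
\frac{D_m}{D_n^2}\sum_{l>L}a_l\sum_\nu\E\big[M_l(F_\nu);\,\cG_\nu\big].
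\end{equation}
If $m\le n^{4/3}$, let every $\cG_\nu$ be the whole probability space. Then
(\ref{CS}) equals $\sum_{l>L}\Omega_l$, which is at most $(n+1)^2n^{-384}$ by
(\ref{Omegabound}). So assume $m>n^{4/3}$.

\medskip
{\it Definition of the events.} Let $k\le n$ be the number of non-zero entries of
$\nu$. If $k=1$ take $\cG_\nu=\emptyset$. These $\nu$ contribute $m/D_m\le2/n$ to
the first sum.

For $k\ge2$ let $Y$ be the $k\times n$ matrix formed by the rows of $A$ with
$\nu_i>0$. Put $W=YY^*$, and let $h_j$ be the complete symmetric function of
degree $j$ of the eigenvalues of $W$. These numbers are almost surely positive.
The matrix $W$ has the same non-zero eigenvalues as a product of two projections
of ranks $k$ and $n$ in Haar random relative position. Hence, for every partition
$\lambda$ with at most two parts,
\begin{equation}\label{meanschur}
\E\,s_\lambda(W)=\frac{s_\lambda(1^k)\,s_\lambda(1^n)}{s_\lambda(1^m)},
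\qquad\text{and}\qquad
\bar h_j:=\E\,h_j=\frac{(k)_j(n)_j}{j!\,(m)_j},
\end{equation}
by the standard formula for the unitary average of a character \cite{Ma}. With
$K=n^6$, define
\[
\cG_\nu=\big\{h_j\le K\bar h_j\ \text{ for all } j\le2n\big\}\cap
\big\{h_n\ge\bar h_n/K\big\}.
\]
This event depends only on the spectrum of $W$.

\medskip
{\it The first estimate.} The law of $W$ is invariant under conjugation by
$U(k)$. Regarding $e_\nu$ as a vector in $\cH_k$, we have
$F_\nu=\widehat Y^*e_\nu$. By Schur's lemma and Lemma~\ref{rep},
\[
\E\big[\cQ_A(\nu)\,\big|\,\operatorname{spec}W\big]=\frac{h_n}{\bar h_nD_m}.
\]
So the events $h_n<\bar h_n/K$ contribute at most $1/K$ in total. By Markov's
inequality, the other condition in $\cG_\nu$ fails with probability at most
$2n/K$. By Cauchy--Schwarz and Lemma~\ref{annealed}, these failures contribute at
most $(n+1)\sqrt{2n/K}$. This proves the first bound in (\ref{two}).

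\medskip
{\it The second estimate.} Fix $l$ with $L<l\le n$, and write
$\lambda=\lambda(l)$. By (\ref{schur2}), the conditional mean of $M_l(F_\nu)$ given
the spectrum of $W$ is a constant multiple of $s_\lambda(W)$. Thus
\begin{equation}\label{cond}
\E\big[M_l(F_\nu);\,\cG_\nu\big]\le\E\,M_l(F_\nu)\cdot
\sup_{\cG_\nu}\frac{s_\lambda(W)}{\E\,s_\lambda(W)} .
\end{equation}
The Jacobi--Trudi formula reads $s_{(a,b)}=h_ah_b-h_{a+1}h_{b-1}$, and Schur
functions of $W$ are non-negative. It follows that $s_\lambda\le h_{n+l}h_{n-l}$,
and, taking $a=b$, that the sequence $h_j$ is log-concave. On the other hand,
(\ref{dim}) and (\ref{meanschur}) give
\[
\frac{\E\,s_\lambda(W)}{\bar h_{n+l}\bar h_{n-l}}
=\frac{2l+1}{n+l+1}\cdot\frac{k-1}{k+n-l-1}\cdot\frac{n-1}{2n-l-1}\cdot
\frac{m+n-l-1}{m-1}\ge\frac{1}{18n^2}.
\]

Put $t=\lceil n^{2/3}\rceil$, so that $t<l$. Log-concavity implies
\[
\log h_{n+l}\le\frac lt\log h_{n+t}-\Big(\frac lt-1\Big)\log h_n .
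\]
On $\cG_\nu$ we bound $h_{n+t}$ and $h_{n-l}$ from above and $h_n$ from below. The
result is
\begin{equation}\label{gain}
\frac{s_\lambda(W)}{\E\,s_\lambda(W)}\le18n^2K^{2l/t}e^{-B},\qquad
B=\log\frac{\bar h_{n+l}}{\bar h_n}-\frac lt\log\frac{\bar h_{n+t}}{\bar h_n}.
\end{equation}

It remains to bound $B$ from below. We have $\log(\bar h_j/\bar h_{j-1})=g(j)$,
where
\[
g(x)=\log\frac{(k+x-1)(n+x-1)}{x\,(m+x-1)} .
\]
Since $k\le n$, for $n\le x\le2n$ we get
\[
g'(x)\ge\frac2{n+x}-\frac1x-\frac1m\ge\frac{x-n}{6n^2}-\frac1m .
\]
Therefore $g(n+y)-y^2/(12n^2)+y/m$ is non-decreasing on $0\le y\le n$. Now $B/l$
is the mean of $g(n+i)$ over $1\le i\le l$ minus its mean over $1\le i\le t$.
Consequently
\[
\frac Bl\ge\frac{l^2/3-t^2}{12n^2}-\frac l{2m}\ge\frac{l^2}{96n^2}.
\]
Here we used $t^2\le l^2/12$, $m>n^{4/3}$ and $l\ge48n^{2/3}$. The inequality
$l>L$ also gives
\[
\frac{2l}t\log K\le\frac{12\,l\log n}{n^{2/3}}\le\frac{l^3}{192n^2}.
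\]
Hence the bound in (\ref{gain}) is at most
\[
18n^2\exp\Big(-\frac{l^3}{192n^2}\Big)\le18n^2\exp\big(-576(\log n)^{3/2}\big).
\]
By (\ref{cond}), the expression (\ref{CS}) is at most this quantity multiplied by
$\sum_l\Omega_l\le(n+1)^2$. This proves the second bound in (\ref{two}).
\end{proof}

\section{The distance between the two samplers}\label{sec6}

We can now prove the results stated in the Introduction. Observe first that
$\cQ_A(\nu)>0$ for all $\nu$ almost surely, since no row of $A$ vanishes.

\begin{lem}\label{mean}
Let $r_A(\nu)\ge0$ be any measurable function of $\nu$ and $AA^*$. Then
\[
\Big|\,\E\sum_\nu\big(\cP_A(\nu)-r_A(\nu)\big)_+
-\E\sum_\nu\cQ_A(\nu)\,e^{-r_A(\nu)/\cQ_A(\nu)}\Big|\le C\delta .
\]
\end{lem}

\begin{proof}
Replace $A$ by $AV$, where $V\in U(n)$ is Haar distributed and independent of
$A$. This changes neither the law of $A$ nor the values of $r_A$ and $\cQ_A$.
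Average over $V$ first, using (\ref{PQ}) and Proposition~\ref{stein}. In (\ref{PT})
take the first bound on $\cG_\nu^c$ and the second on $\cG_\nu$. Summing over
$\nu$, the total error is at most $C\delta+C/n$, by Proposition~\ref{trunc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{optimal}]
Take $r_A=\cR_A$ in Lemma~\ref{mean}. By Jensen's inequality,
$\sum_\nu\cQ_A\,e^{-\cR_A/\cQ_A}\ge\exp(-\sum_\nu\cR_A)=1/e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put
\[
\Phi_\tau=\sum_\nu\big(\cP_A(\nu)-\tau\cQ_A(\nu)\big)_+
=\max_{B\subset\cN}\big(\cP_A(B)-\tau\cQ_A(B)\big).
\]
Lemma~\ref{mean} with $r_A=\tau\cQ_A$ gives $|\E\Phi_\tau-e^{-\tau}|\le C\delta$
for every $\tau\ge0$.

By Lemma~\ref{lip} of the Appendix, $\Phi_\tau$ is a Lipschitz function on $U(m)$
for the Hilbert--Schmidt distance, with constant $C(1+\tau)$. A function on $U(m)$
with Lipschitz constant $\Lambda$ deviates from its mean by more than $y$ with
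probability at most $2\exp(-cmy^2/\Lambda^2)$, see \cite{MM}. Apply this with
$y=\delta$ to all multiples $\tau$ of $1/n$ in $[0,1+\log n]$. There are at most
$n^2$ of them, and $mn^{-1/3}\ge n^{2/3}$. So for large $n$ the bound
$|\Phi_\tau-e^{-\tau}|\le C\delta$ holds at all these points with probability at
least $1-\exp(-cmn^{-1/3})$.

Both $\Phi_\tau$ and $e^{-\tau}$ are non-negative, non-increasing and
$1$-Lipschitz in $\tau$. The bound therefore extends to all $\tau\ge0$, with an
additional error $O(1/n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tests}]
By (\ref{hockey}), $\cP_A(B)\le\tau b+e^{-\tau}+C\delta$ for all $\tau\ge 0$. The
choice $\tau=\log(1/b)$ gives the upper bound. Applying that bound to the
complement of $B$, we get
\[
\cP_A(B)\ge b+(1-b)\log(1-b)-C\delta\ge b^2/2-C\delta .\qedhere
\]
\end{proof}

\appendix

\section{Dependence of the samplers on the interferometer}

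\begin{lem}\label{lip}
Let $A$ consist of the first $n$ columns of $U\in U(m)$. For every
$B\subset\cN$, the functions $\cP_A(B)$ and $\cQ_A(B)$ are Lipschitz in $U$ for
the Hilbert--Schmidt distance, with an absolute constant.
\end{lem}

\begin{proof}
The geodesic distance on $U(m)$ is at most $\pi/2$ times the Hilbert--Schmidt
distance. So it suffices to bound derivatives along the paths $Ue^{sJ}$, with $J$
skew-Hermitian, by $C\|J\|_{HS}$.

Let $\chi(s)$ be a path of unit vectors, let $\dot\chi_\perp$ be the part of its
derivative orthogonal to $\chi$, and let $\Pi$ be an orthogonal projection. Then
\[
\Big|\frac{d}{ds}\langle\chi,\Pi\chi\rangle\Big|
=2\big|\mathrm{Re}\langle\dot\chi_\perp,(\Pi-\tfrac12)\chi\rangle\big|
\le\|\dot\chi_\perp\| .
\]
We take for $\Pi$ the projection onto the span of the $e_\nu$ with $\nu\in B$.

For $\cP_A$ the vector is $\chi=\widehat Ue$, with $e$ regarded as an element of
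$\cH_m$. Here $\dot\chi_\perp=\widehat U\sum_{j\le n}\sum_{i\ne j}J_{ij}E_{ij}e$.
The vectors $E_{ij}e$ in this sum are mutually orthogonal and have norm at most
$\sqrt2$. Hence $\|\dot\chi_\perp\|\le\sqrt2\,\|J\|_{HS}$.

For $\cQ_A$ we take $\chi=k_{Au}$ as in Lemma~\ref{rep}, and average over $u$ at
the end. This $\chi$ is the $n$-th tensor power of the unit vector $Au$. So
$\|\dot\chi_\perp\|\le\sqrt n\,|Ju|$, where $u$ is extended by zeros to
$\mathbb{C}^m$. Finally $n\,\E_u|Ju|^2\le\|J\|_{HS}^2$.
\end{proof}

\end{document}
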